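\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\TT{{\mathbb T}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cL{{\mathcal L}}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fq{{\mathfrak q}}
\def\fr{{\mathfrak r}}
\def\rb{\bar\rho}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}

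\begin{document}

\title{Ranks of elliptic curves in a $p$-class field tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. For a class of elliptic curves $E$ over $\Q$, which
is infinite for every $p$, we construct a number field $k$ such that $E$ has
infinite rank over the maximal unramified pro-$p$ extension of $k$. This
extension contains fields of arbitrarily large degree $n$ over which the rank
is at least $(1-\frac1p)\,n/\log_p n$, a bound that is optimal up to the
logarithm. Under a further hypothesis, we determine the rank over a related
family of fields of bounded root discriminant, and show that it agrees with
the Birch--Swinnerton-Dyer conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Root numbers suggest that an elliptic curve can acquire many new points in a
pro-$p$ extension, even when no prime ramifies in it. Following a suggestion
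of Boston, Mazur and Rubin studied infinite $p$-class field towers of
imaginary quadratic fields. Under a parity hypothesis, they proved that the
corank of the $p^\infty$-Selmer group is unbounded in such a tower (\cite{MR}
Theorem 2.19). To deduce the existence of points one would need the
finiteness of Tate--Shafarevich groups. The classical constructions of
Mordell--Weil groups of infinite rank, by quadratic twists \cite{FJ} or by
Heegner points in anticyclotomic extensions \cite{CV2}, do not apply, because
the root discriminants of their fields are unbounded.

Write $k_\infty$ for the $p$-class field tower of a number field $k$, that is,
its maximal unramified pro-$p$ extension. Let $E$ be a semistable elliptic
curve over $\Q$ with a prime of bad reduction $q\equiv-1 \bmod p$, where $p$
is odd. Under the hypotheses of \S\ref{ssHyp} and a condition on a class
number, we construct a number field $k$, and fields
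$k\subset k'\subset k_\infty$ of arbitrarily large degree $n=[k':k]$, with
$$
 \rk E(k')\ \ge\ \Bigl(1-\frac1p\Bigr)\frac{n}{\log_p n}
$$
(Theorem \ref{thmTower}). Descent shows that the rank is always $O(n)$. For
each $p$ the result applies to infinitely many curves, and for $p=3$ it
applies to $X_1(11)$ (Corollary \ref{corEx}). The points are defined over ring
class fields of CM fields $M$ of growing degree. When a certain period of $E$
is prime to $p$, as it is for $X_1(11)$, we prove the exact formula
$$
 \rk E(L)=\ord_{s=1}L(E/L,s)=\Bigl(1-\frac1e\Bigr)[L:M]
$$
for the relevant $p$-extensions $L/M$, where $e$ is the ramification index at
a chosen prime above $q$ (Corollary \ref{corBSD}). Our fields $k$ are not
imaginary quadratic, so the existence of points in the particular towers of
\cite{MR} remains open.

We use Heegner points on a different Shimura curve for each layer $F$ of a
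totally real $p$-tower, as Darmon and Tian \cite{DT} proposed for Kummer
towers. By an idea of Bertolini and Darmon \cite{BD}, such a point can be
detected in a group of connected components above $q$, where its image is a
toric period of the base change of $E$ to $F$. The difficulty is to show that
this period remains prime to $p$ as $F$ grows (Theorem \ref{thmPeriod}).
Modulo $p$ it only involves the fixed points of $\Gal(F/\Q)$, in the spirit of
the Smith theory of Treumann and Venkatesh \cite{TV}. We prove that the
eigenform does not vanish on these fixed points, by keeping track of the
action of $\Gal(F/\Q)$ in the Taylor--Wiles method.

\section{Notation and preliminary results}

\subsection{The curve and the fields}\label{ssHyp}

Throughout, $E$ is a semistable elliptic curve over $\Q$ of conductor $N$ and
minimal discriminant $\Delta_E$, $p$ is an odd prime, and $K$ is an imaginary
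quadratic field. We write $\rb$ for the Galois representation on $E[p]$, and
we assume the following.
\begin{itemize}
\item[(H1)] $p\nmid N$, the image of $\rb$ is $\GL_2(\F_p)$, and
$p\nmid\ord_\ell\Delta_E$ for all $\ell\mid N$.
\item[(H2)] $K$ is unramified at the primes dividing $Np$. The number of prime
factors of $N$ that are inert in $K$ is odd, and one of them, $q$, satisfies
$q\equiv-1\bmod p$.
\end{itemize}
By (H1), $\rb$ is ramified at every prime dividing $N$. We fix a prime
$\ell_0\nmid N$ that is inert in $K$ and has $\ell_0\equiv1+p\bmod p^2$. We
also fix embeddings of $\overline\Q$ in $\C$ and in $\overline\Q_p$. A
congruence with no modulus is taken modulo the maximal ideal of
$\overline\Z_p$.

\smallskip
\begin{tabular}{ll}
$\F$, $\cO$ & the field with $p^2$ elements, and its ring of Witt vectors.\\
$\hat F$ & the finite ad\`eles of a number field $F$.\\
$G_F$ & the absolute Galois group of $F$.\\
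$N\lambda$ & the norm of a prime $\lambda$.\\
$a_\lambda$ & the trace of Frobenius of $E$ at a prime $\lambda\nmid N$.
\end{tabular}
\smallskip

Call a finite Galois $p$-extension $F/\Q$ \emph{allowable} if every prime
$\ell$ that ramifies in it has decomposition group of order $p$, is inert in
$K$, and satisfies
$$
 \ell\nmid N,\qquad \ell\equiv1\bmod p^2,\qquad a_\ell\equiv0\bmod p .
$$
From now on $F$ denotes an allowable field, and we put
$$
 \Gamma=\Gal(F/\Q),\qquad d=[F:\Q],\qquad M=KF .
$$
Thus $F$ is totally real and unramified at the primes dividing $Np\ell_0$. The
abelianisation of $\GL_2(\F_p)$ is $\F_p^\times$, so $M\cap\Q(E[p])=\Q$ and
$\rb(G_M)=\GL_2(\F_p)$. Since $-1$ lies in the commutator subgroup of
$\GL_2(\F_p)$, Chebotarev's theorem gives the following.

\begin{lemma}\label{lemEis}
In any finite abelian extension of $F$, infinitely many primes $\lambda$ of
$F$ split completely and satisfy $a_\lambda\not\equiv N\lambda+1$.
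\end{lemma}

\subsection{Quaternionic forms and toric periods}

Write $N=N^+N^-$, where $N^-$ is the product of the factors inert in $K$. Let
$B$ be the definite quaternion algebra over $\Q$ of discriminant $N^-$. Fix an
embedding $K\subset B$ and an Eichler order $R$ of level $N^+$ with
$R\cap K=\cO_K$. Let $T\subset G$ be the algebraic groups over $\Q$ given by
$K^\times/\Q^\times\subset B^\times/\Q^\times$.

Let $\cX_F$ be the quotient of $G(\hat F)$ by the image of
$(R\otimes\hat\cO_F)^\times$. We call the class of $1$ its base point. The set
$\cX_F$ is a restricted product over the primes $\lambda$ of $F$. The factor
at $\lambda$ is the set of vertices of the Bruhat--Tits tree of
$\PGL_2(F_\lambda)$ if $\lambda\nmid N$, its set of directed edges if
$\lambda\mid N^+$, and a set with two elements if $\lambda\mid N^-$. For a
finite set $S$ of rational primes not dividing $N$, we define $\cX_F(S)$ by
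replacing vertices with directed edges at the primes above $S$. The group
$G(F)\rtimes\Gamma$ acts on these sets.

A \emph{form} on $\cX_F(S)$ is a function on the finite set
$G(F)\backslash\cX_F(S)$. The operator $T_\lambda$ sums over the neighbours of
a vertex, and $U_\lambda$ sums over the $N\lambda$ edges that continue a
directed edge without backtracking. By modularity, solvable base change, the
Jacquet--Langlands correspondence and multiplicity one, there is a form
$$
 \varphi_F:\cX_F\to\Z,\qquad T_\lambda\varphi_F=a_\lambda\varphi_F
 \quad(\lambda\nmid N),
$$
whose values have no common factor, and it is unique up to sign. As $\Gamma$
has odd order, it fixes $\varphi_F$.

For $y\in\cX_F(S)$, let $V_y$ be its stabiliser in $T(\hat F)$, and put
$C_y=T(F)\backslash T(\hat F)/V_y$. We identify this finite group with the
Galois group of an abelian extension of $M$. For a form $f$ and a character
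$\chi$ of $C_y$, the toric period is
$$
 P(f,\chi,y)=\sum_{t\in C_y}\chi(t)f(ty).
$$

\begin{remark}\label{rmUnits}
The map $t\mapsto t/\bar t$ embeds the finite group $T(F)\cap V_y$ in the
roots of unity of $M$. Its order is therefore prime to $p$, because $p$ is
unramified in $M$. Hence, if $V'\subset V_y$ is open and
$C'=T(F)\backslash T(\hat F)/V'$, the kernel of $V_y/V'\to C'$ has order $u$
prime to $p$. For any function $g$ on $C'$ we have
\begin{equation}\label{eqUnfold}
 u\sum_{t\in C'}g(t)=\sum_{t\in C_y}\ \sum_{v\in V_y/V'}g(tv).
\end{equation}
\end{remark}

\subsection{Results on $L$-values and on flatness}

We shall use two theorems from the literature. For the first, note that $E$
has no complex multiplication.

\begin{theorem}\label{thmGZ}
{\bf (Waldspurger \cite{Wal}, Yuan--Zhang--Zhang \cite{YZZ},
Nekov\'a\v{r} \cite{N1,N2})}
Let $\chi$ be a character of $T(F)\backslash T(\hat F)$ of finite order.

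{\rm (a)} If $P(\varphi_F,\chi,y)\ne0$ for some $y\in\cX_F$ with
$\chi(V_y)=1$, then $L(E/M,\chi,1)\neq0$, and $\chi$ does not occur in
$E(M^{\rm ab})\otimes\C$.

{\rm (b)} Let $X$ be a Shimura curve over $F$, and $\Psi:X\to E$ a morphism
over $F$ that sends the Hodge class of each component to zero in $E\otimes\Q$.
Suppose that the image of some point with complex multiplication by $M$ has
non-zero $\chi$-component. Then $L(E/M,\chi,s)$ has a simple zero at $s=1$,
and $\chi$ occurs exactly once in $E(M^{\rm ab})\otimes\C$.
\end{theorem}

\begin{theorem}\label{thmBr}
{\bf (Brochard \cite{Br})}
Let $\Lambda\to A$ be a local homomorphism of Artinian local rings, such that
the embedding dimension of $A$ is at most that of $\Lambda$. If a non-zero
finitely generated $A$-module is flat over $\Lambda$, then it is free over
$A$. In that case $A$ is flat over $\Lambda$, and $A/\fm_\Lambda A$ is a
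complete intersection.
\end{theorem}

\section{Toric periods and base change}

Our goal here is to show that a toric period of $\varphi_\Q$ which is prime to
$p$ gives rise to a toric period of $\varphi_F$ which is prime to $p$ (Theorem
\ref{thmPeriod}).

The starting point is that the sum of a $\Gamma$-invariant function over a
finite $\Gamma$-set is congruent to its sum over the fixed points. Applied to
Hecke operators, this shows that the restriction of $\varphi_F$ to $\cX_\Q$ is
an eigenform modulo $p$, with the same eigenvalues as $\varphi_\Q$. Applied to
$C_y$, it expresses a period of $\varphi_F$ through that restriction.

However, the restriction might be zero. To exclude this, we follow Diamond's
approach to multiplicity one \cite{Di}, with Theorem \ref{thmBr} in place of
patching. We present the Hecke algebra as a complete intersection, using
generators that are permuted by $\Gamma$. The residue symbol then provides a
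$\Gamma$-invariant generator of the module of forms.

Let $S$ be the set of primes ramified in $F$, and let $\alpha\in\F$ be a square
root of $-1$. If $N\lambda\equiv1$ and $a_\lambda\equiv0$, write
$\alpha_\lambda\in\cO$ for the root of $X^2-a_\lambda X+N\lambda$ that lifts
$\alpha$. The \emph{stabilisation} at $\lambda$ of a form $f$ with
$T_\lambda f=a_\lambda f$ is the form whose value on the edge from $v$ to $v'$
is $f(v')-\alpha_\lambda^{-1}f(v)$. The operator $U_\lambda$ acts on it by
$\alpha_\lambda$. We write $\varphi^S_{F,\alpha}$ for the stabilisation of
$\varphi_F$ at all primes above $S$, and similarly over $\Q$.

\begin{lemma}\label{lemStab}
Stabilisation is injective on $\F$-valued forms on which $T_\mu$ acts by
$a_\mu$ for all but finitely many $\mu$.
\end{lemma}

\begin{proof}
If the stabilisation of $f$ at $\lambda$ vanishes, then $f$ takes the same
value on any two neighbours of a vertex. So it is invariant under
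$\SL_2(F_\lambda)$, and by strong approximation it factors through the reduced
norm. Thus $T_\mu f=(N\mu+1)f$ for the primes $\mu$ that split in some abelian
extension of $F$, and $f=0$ by Lemma \ref{lemEis}.
\end{proof}

For each $\ell\in S$, choose a prime $\lambda\mid\ell$ of $F$ and a uniformiser
$\varpi_\lambda$. Its norm $\pi_\ell$ is a uniformiser of $\Q_\ell$. Let
$W=\mathrm{ad}^0\rb\otimes\F$. Frobenius at $\ell$ acts on $W$ with
eigenvalues $1,-1,-1$, and $\ell\equiv1$, so
$$
 H^1(\Q_\ell,W)=\Hom(\Q_\ell^\times,\F)\qquad(\ell\in S).
$$
Let $\cL_\ell$ be the line of homomorphisms that vanish on $\pi_\ell$. Let
$\cL_p\subset H^1(\Q_p,W)$ consist of the finite flat classes. At all other
primes let $\cL_\ell$ consist of the unramified classes.

\begin{lemma}\label{lemTW}
There is a finite set $Q$ of primes $\ell\nmid Np$, split completely in
$F(\mu_p)$ and with $a_\ell\equiv0$, such that
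$$
 H^1_Q=\{c\in H^1(\Q,W): c_\ell\in\cL_\ell\text{ for all }\ell\notin Q\}
$$
has dimension $|Q|$.
\end{lemma}

\begin{proof}
The dimension of the local condition minus that of the local invariants is $1$
at $p$ (\cite{DDT} \S2.4), $1$ at the primes of $Q$, $-1$ at infinity, and $0$
elsewhere. By the Greenberg--Wiles formula (\cite{DDT} \S2.3), it is enough to
choose $Q$ so that the dual Selmer group vanishes.

The argument for this is that of Taylor and Wiles. Let $c\in H^1(\Q,W(1))$ be
non-zero. The field $L=F(E[p])$ has Galois group $\Gamma\times\GL_2(\F_p)$, and
$H^1(\Gal(L/\Q),W(1))=0$. Indeed, for $p\neq5$ the groups $H^i(\SL_2(\F_p),W)$
vanish for $i=0,1$ (\cite{DDT} \S2.8), and for $p=5$ the scalar matrix $2$
acts on $W(1)$ by $-1$. So $c(G_L)\ne0$, and it spans the irreducible module
$W(1)$.

Take $\sigma\in G_F$ with $\rb(\sigma)$ of order $4$ in $\SL_2(\F_p)$. As
$(\sigma-1)W(1)\neq W(1)$, we can multiply $\sigma$ by an element of $G_L$ to
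ensure that $c(\sigma)\notin(\sigma-1)W(1)$. Chebotarev's theorem now gives a
prime of the required kind at which $c$ is locally non-zero. Adding such
primes one at a time kills the dual Selmer group.
\end{proof}

\begin{proposition}\label{propFix}
{\rm (a)} Every $\F$-valued form on $\cX_\Q(S)$ on which $T_\ell$ acts by
$a_\ell$ for $\ell\nmid Np$, $\ell\notin S$, and $U_\ell$ acts by $\alpha$ for
$\ell\in S$, is a multiple of the reduction of $\varphi^S_{\Q,\alpha}$.

{\rm (b)} There is a $\Gamma$-fixed element $z\in\cX_F(S)$ with
$\varphi^S_{F,\alpha}(z)\not\equiv0$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of primes of $F$ above $S\cup Q$, and put
$g=|\Sigma|$. Write $\psi$ for the stabilisation of $\varphi_F$ at $\Sigma$.
It is $\Gamma$-invariant, and $\psi\not\equiv0$ by Lemma \ref{lemStab}.

\smallskip
\emph{Step 1: the Hecke algebra.}
Let $\Delta\cong(\Z/p)^g$ be the product of the quotients of order $p$ of the
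groups $(\cO_F/\lambda)^\times$, for $\lambda\in\Sigma$. The ratio of the
diagonal entries maps the product of the Iwahori subgroups at $\Sigma$ onto
$\Delta$, and the kernel defines a $\Delta$-cover of $\cX_F(S\cup Q)$. Let
$\cS$ be the module of $\cO$-valued forms on this cover. Then
$\cS_0=\cS^\Delta$ is the module of forms on $\cX_F(S\cup Q)$.

On $\cS$ the operator $U_\lambda$ depends on a uniformiser. Above $\ell\in Q$
we use $\ell$, and above $\ell\in S$ we use conjugates of the chosen
$\varpi_\lambda$. The ratio of two conjugates at the same prime reduces to a
$p$-th root of unity. This is trivial in $\Delta$, because
$\ell\equiv1\bmod p^2$. Hence $\Gamma$ permutes the operators $U_\lambda$.

Consider the commutative $\cO$-algebra of endomorphisms of $\cS$ generated by
$\Delta$, the $U_\lambda$, and the $T_\lambda$ with $\lambda\nmid Np$,
$\lambda\notin\Sigma$. Let $\TT$, $\cM$ and $\cM_0$ be the localisations of
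this algebra, of $\cS$ and of $\cS_0$ at the maximal ideal defined by $\psi$.
The group $\Gamma$ acts compatibly on all three.

We use the following standard facts (see \cite{Ca2}, \cite{DDT}, \cite{Ge}).
The algebra $\TT$ is reduced. There is a lift $\rho:G_F\to\GL_2(\TT)$ of
$\rb$, with cyclotomic determinant, which is unramified with trace of
Frobenius $T_\lambda$ outside $Np$ and $\Sigma$. Its finite quotients are
finite flat above $p$. At $\lambda\mid N$, every element of inertia has
characteristic polynomial $(X-1)^2$. At $\lambda\in\Sigma$, $\rho$ is a sum of
two characters. The one lifting $\alpha$, viewed as a character of
$F_\lambda^\times$, sends the chosen uniformiser to $U_\lambda$ and maps the
units onto the $\lambda$-factor of $\Delta$.

\smallskip
\emph{Step 2: freeness and duality.}
Choose a prime $\fr\nmid N$ of $F$ with $N\fr\equiv-1$ and
$a_\fr\not\equiv0$. Let $\cS'$ and $\cS_0'$ be the modules obtained by using
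edges in place of vertices at $\fr$. An Iwahori subgroup at $\fr$ has no
element of order $p$, so at this level the stabilisers in $G(F)$ have order
prime to $p$. Thus $\cS'$ is free over $\cO[\Delta]$.

The operator $T_\fr$ is the composition of a pullback $\cS\to\cS'$ and a trace
$\cS'\to\cS$, and it is invertible on $\cM$. So $\cM$ is a direct summand of
$\cS'$, and it is free over $\cO[\Delta]$. In particular, the norm identifies
its $\Delta$-coinvariants with $\cM_0$.

For $z\in G(F)\backslash\cX_F(S\cup Q)$, let $w_z$ be the order of the
stabiliser in $G(F)$ of a representative. Let $z^*$ be obtained from $z$ by
reversing the edges at $\Sigma$. The pairing
$$
 [f,f']=\sum_z w_z^{-1}f(z)f'(z^*)
$$
on $\cS_0[1/p]$ is symmetric and $\Gamma$-invariant, and the Hecke operators
are self-adjoint for it. The dual lattice of $\cS_0$ is
$$
 \cS_0^\vee=\{f: f(z)\in w_z\cO\text{ for all }z\}\subset\cS_0 .
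$$
The lattice $\cS_0'$ is self-dual, and traces are adjoint to pullbacks, so
$T_\fr\cS_0\subset\cS_0^\vee$. It follows that $\cM_0\subset\cS_0^\vee$, and
that the pairing is perfect on $\cM_0$.

\smallskip
\emph{Step 3: generators.}
Put $A=\TT/p\TT$. We claim that its maximal ideal is generated by a family of
$g$ elements permuted by $\Gamma$. Let $Y$ be the quotient of $\fm_A/\fm_A^2$
by the span of the $U_\lambda-\alpha$ with $\lambda$ above $S$. By Nakayama's
lemma for $\F[\Gamma]$, it suffices to show that the space of
$\Gamma$-invariant functionals on $Y$ has dimension at most $|Q|$.

Such a functional is a homomorphism $\theta:A\to\F[\epsilon]/(\epsilon^2)$, and
$\theta\circ\rho$ defines a class in $H^1(F,W)$. By Step 1 this class
determines $\theta$. It is $\Gamma$-invariant, since a lift of $\rb$ is
determined by its traces. As $W^{G_F}=0$, it is the restriction of a unique
class $c\in H^1(\Q,W)$. We check that $c\in H^1_Q$.

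At $\lambda\mid N$, inertia acts in $\theta\circ\rho$ through its tame pro-$p$
quotient. A generator acts by a matrix with characteristic polynomial
$(X-1)^2$ and non-scalar reduction, and all such matrices are conjugate. So
the class is unramified at $\lambda$. Since $F/\Q$ is unramified outside $S$,
we get $c_\ell\in\cL_\ell$ for all $\ell\notin S\cup Q\cup\{p\}$.

Finite flat models are unique over unramified extensions of $\Z_p$, so they
descend along such extensions. This gives $c_p\in\cL_p$. For $\ell\in S$, the
restriction of $c_\ell$ to $F_\lambda$ is its composition with the norm. So
$\theta(U_\lambda)=\alpha$ says that $c_\ell(\pi_\ell)=0$. The claim now
follows from Lemma \ref{lemTW}.

\smallskip
\emph{Step 4: multiplicity one.}
The ring $\F[\Delta]$ has embedding dimension $g$. Write $\fa$ for its maximal
ideal. By Theorem \ref{thmBr}, $\cM/p\cM$ is free over $A$, the ring $A$ is
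flat over $\F[\Delta]$, and $A_0=A/\fa A$ is a complete intersection. Hence
$\cM$ is free over $\TT$. Its rank is $1$, because the eigenspace of $\psi$ in
characteristic zero is a line. Therefore $\bar\cM_0=\cM_0/p\cM_0$ is free of
rank $1$ over $A_0$. As it is self-dual, its space of eigenvectors has
dimension $1$.

Steps 1--4 apply equally with $\Q$ in place of $F$, keeping the sets $S$ and
$Q$ and using the uniformisers $\pi_\ell$ above $S$. Stabilising at $Q$ and
using Lemma \ref{lemStab}, we obtain (a).

\smallskip
\emph{Step 5: an invariant generator.}
Step 3 gives an equivariant surjection $\F[[X_1,\dots,X_g]]\to A$, where
$\Gamma$ permutes the variables. Let $J$ be the preimage of $\fa A$. Since
$A_0$ is an Artinian complete intersection, $J/J^2$ is free of rank $g$ over
$A_0$. By flatness we have an equivariant surjection
$$
 J/J^2\longrightarrow \fa A/\fa^2A\cong(\fa/\fa^2)\otimes_\F A_0 ,
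$$
and comparing ranks shows that it is an isomorphism. The $p$-group $\Gamma$
acts trivially on the line $\bigwedge^g(\fa/\fa^2)$, so $\bigwedge^g(J/J^2)$
has an invariant generator.

The Grothendieck residue gives an isomorphism
$$
 \Hom_{A_0}\Bigl(\textstyle\bigwedge^g(J/J^2),\
 A_0\,dX_1\wedge\dots\wedge dX_g\Bigr)\cong\Hom_\F(A_0,\F),
$$
which is compatible with changes of variables, and is therefore equivariant.
The group $\Gamma$ has odd order, so it fixes $dX_1\wedge\dots\wedge dX_g$.
Thus $\Hom_\F(A_0,\F)$ has an invariant generator. The pairing of Step 2
identifies this module with $\bar\cM_0^{\otimes2}$, where the tensor product is
over $A_0$.

The module $\bar\cM_0^{\otimes d}$ also has an invariant generator, namely the
product of the conjugates of any generator of $\bar\cM_0$. As $d$ is odd, we
conclude that $\bar\cM_0$ has an invariant generator. Lift it to $f\in\cM_0$.

\smallskip
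\emph{Step 6: a fixed point.}
The reduction of $\psi$ is a non-zero eigenvector and the pairing is perfect,
so $[f,\psi]\not\equiv0$. Since $\cM_0\subset\cS_0^\vee$, the function
$w_z^{-1}f(z)$ is integral, and it is $\Gamma$-invariant modulo $p$. Hence
$\psi(z)\not\equiv0$ for some $\Gamma$-fixed class $z$. As
$\psi\in\cS_0^\vee$, this forces $p\nmid w_z$.

The stabiliser in $G(F)\rtimes\Gamma$ of a representative of $z$ is an
extension of $\Gamma$ by a group of order $w_z$. A Sylow $p$-subgroup maps
isomorphically to $\Gamma$, and so defines a class in $H^1(\Gamma,G(F))$. This
set classifies the quaternion algebras over $\Q$ that become isomorphic to $B$
over $F$. It is trivial because $d$ is odd. So $z$ has a $\Gamma$-fixed
representative in $\cX_F(S\cup Q)$.

Finally, $\psi(z)$ is a linear combination of values of
$\varphi^S_{F,\alpha}$, indexed by the ways of choosing an endpoint of each
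edge above $Q$. Choices in the same $\Gamma$-orbit contribute equally. Some
fixed choice must therefore contribute a unit, which proves (b).
\end{proof}

By a \emph{unit pair} we mean an element $x\in\cX_\Q$ that agrees with the base
point away from $\ell_0$, together with a character $\chi_0$ of $C_x$ of order
prime to $p$, such that $P(\varphi_\Q,\chi_0,x)\not\equiv0$. Given such a
pair, let $\chi_0^{1/d}$ be the power of $\chi_0$ whose $d$-th power is
$\chi_0$, and put $\chi_F=\chi_0^{1/d}\circ N_{F/\Q}$. This character of
$T(\hat F)$ is $\Gamma$-invariant, and its restriction to $T(\hat\Q)$ is
$\chi_0$.

\begin{theorem}\label{thmPeriod}
Let $(x,\chi_0)$ be a unit pair. Then for every allowable field $F$,
$$
 P(\varphi_F,\chi_F,x)\not\equiv0 .
$$
\end{theorem}

\begin{proof}
Let $f$ be the reduction of $\varphi^S_{F,\alpha}$. We first describe the
$\Gamma$-fixed elements of $\cX_F(S)$. Away from $S$ they come from $\cX_\Q$,
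since the local extensions are unramified of odd degree. Above $\ell\in S$
they are given by an edge of the tree of $\PGL_2(F_\lambda)$ fixed by
$\Gal(F_\lambda/\Q_\ell)$, for one prime $\lambda\mid\ell$. This extension is
tame and totally ramified of degree $p$. So the fixed subtree is the tree of
$\PGL_2(\Q_\ell)$, with each edge divided into $p$ segments.

Define a form $\Phi$ on $\cX_\Q(S)$ by evaluating $f$ on the first segment of
each edge above $S$. Apply $\prod_{\lambda\mid\ell}U_\lambda$ to $f$ at a fixed
element, and discard the terms that are not fixed. We find that
$\alpha^{d/p}$ times the value of $f$ on a segment is the sum of its values on
the segments that continue it. Inside an edge there is only one such segment.
It follows that $\Phi$ determines $f$ on all fixed elements, so $\Phi\ne0$ by
Proposition \ref{propFix}(b). It also follows that $U_\ell\Phi=\alpha^d\Phi$.

For $\ell\notin S$ and $\ell\nmid Np$, the same argument with
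$\prod_{\lambda\mid\ell}T_\lambda$ shows that $T_\ell$ acts on $\Phi$ by
$$
 \prod_{\lambda\mid\ell}a_\lambda\equiv a_\ell^{\,d}\equiv a_\ell .
$$
Now $\beta=\alpha^d$ is again a square root of $-1$. By Proposition
\ref{propFix}(a) for $\beta$, the form $\Phi$ is a non-zero multiple of the
reduction of $\varphi^S_{\Q,\beta}$.

Choose $x'\in\cX_\Q(S)$ whose edges start at the vertices of $x$, and let
$x''\in\cX_F(S)$ be given by their first segments. A prime $\lambda$ above $S$
is inert in $M$, so $T(F_\lambda)$ fixes the base vertex and permutes the edges
leaving it transitively. Summing a stabilised form over these edges multiplies
the original form by $a_\lambda-(N\lambda+1)\alpha_\lambda^{-1}$, which is a
unit. By \eqref{eqUnfold}, $P(\varphi_F,\chi_F,x)$ is congruent to a unit
multiple of $P(f,\chi_F,x'')$. Similarly $P(\varphi_\Q,\chi_0,x)$ is congruent
to a unit multiple of $P(\Phi,\chi_0,x')$.

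It remains to prove that $(C_{x''})^\Gamma=C_{x'}$, for then
$P(f,\chi_F,x'')=P(\Phi,\chi_0,x')$ in $\overline\F_p$. Put $V=V_{x''}$, so
that $V^\Gamma=V_{x'}$, and consider the exact sequence
$$
 1\to T(F)\cap V\to T(F)\times V\to T(\hat F)\to C_{x''}\to1 .
$$
The first group has order prime to $p$. The group $H^1(\Gamma,T(F))$ embeds in
$H^1(\Q,T)$, which is killed by $2$, so it is trivial. Lastly
$H^1(\Gamma,V)=0$. Indeed, above $\ell\in S$ the group $V$ is pro-$\ell$. At
the other primes it is a quotient of unit groups of orders obtained by
unramified base change, and these are cohomologically trivial. Taking
invariants gives the required equality.
\end{proof}

\begin{remark}
For trivial $\chi_0$ the theorem implies that $L(E/M,1)\neq0$. Non-vanishing
statements of this kind can also be approached through the Iwasawa main
conjecture for Hilbert modular forms (see Wan \cite{Wan}). In the next section
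we need the period to be non-zero modulo $p$.
\end{remark}

\section{The $p$-class field tower}

Let $F\ne\Q$ be allowable, and fix one prime $\fq$ of $F$ above $q$. It is
inert in $M$, and $\kappa=N\fq$ is congruent to $-1$ modulo $p$. Let $\fn$ be a
product of distinct primes $\lambda\nmid Np\ell_0$ of $F$ that are inert in
$M$ and have $a_\lambda\not\equiv0$.

Fix an embedding $\overline\Q\subset\overline F_\fq$, and normalise the
valuation by $\ord q=1$. Over the maximal unramified extension of $F_\fq$, the
curve $E$ is a Tate curve. The valuation of the Tate parameter of a point
defines a homomorphism
$$
 \val:E(\overline F_\fq)\to\Q/\Z .
$$
It is invariant under inertia. On points defined over an extension of
ramification index $e$, it takes values in $\frac1e\Z/\Z$.

\begin{theorem}\label{thmMain}
Let $(x,\chi_0)$ be a unit pair. Let $\chi$ be a character of
$T(F)\backslash T(\hat F)$ of $p$-power order, unramified outside $\fq\fn$.
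Then the order of vanishing of $L(E/M,\chi\chi_F,s)$ at $s=1$ and the
multiplicity of $\chi\chi_F$ in $E(M^{\rm ab})\otimes\C$ are both equal to $1$
if $\chi$ is ramified at $\fq$, and to $0$ otherwise.
\end{theorem}

\begin{proof}
Let $y\in\cX_F$ be obtained from $x$ by moving to a neighbouring vertex at each
$\lambda\mid\fn$. By \eqref{eqUnfold}, this multiplies the period by
$\prod_{\lambda\mid\fn}a_\lambda$ and by a unit. So Theorem \ref{thmPeriod}
gives
\begin{equation}\label{eqUnit}
 P(\varphi_F,\chi_F,y)\not\equiv0 .
\end{equation}
Note that $\chi$ is tamely ramified and that $\chi\equiv1$. If it is unramified
at $\fq$, then it is a character of $C_y$ with
$P(\varphi_F,\chi\chi_F,y)\neq0$, and Theorem \ref{thmGZ}(a) applies.

Suppose that $\chi$ is ramified at $\fq$. The group $T(F_\fq)$ is contained in
$V_y$, and it is the product of a pro-$q$ group and a cyclic group of order
$\kappa+1$. Let $V'\subset V_y$ be obtained by removing the cyclic factor. Let
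$H'/M$ be the extension with Galois group $C'=T(F)\backslash T(\hat F)/V'$. By
Proposition \ref{propVal} below, there are a Heegner point $Z'\in E(H')$ and an
integer $b$ prime to $p$ with
$$
 \val(tZ')=\frac{b\,\varphi_F(ty)}{\kappa+1}\qquad(t\in C').
$$

The inertia group at $\fq$ is the kernel of $C'\to C_y$. By Remark
\ref{rmUnits}, its order is $\kappa+1$ up to a factor prime to $p$. Let
$H\subset H'$ be the fixed field of its intersection with $\ker\chi$. Put
$D=\Gal(H/M)$, and let $Z\in E(H)$ be the trace of $Z'$. The inertia group
$I\subset D$ is cyclic of order $p^j$ with $j\ge1$, and $D/I=C_y$. The map
$\nu=p^j\val \bmod p$ is a homomorphism $E(H)\to\F_p$, and
$\nu(tZ)=b'\varphi_F(ty)$ for some $b'\in\F_p^\times$ independent of $t$.

Let $H^-$ be the fixed field of the subgroup of order $p$ in $I$. The curve $E$
has no $p$-torsion over $H$, because $H/M$ is abelian and $\rb$ is surjective
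on $G_M$. So $E(H)/E(H^-)$ has no $p$-torsion either. Let $\cO'$ be a finite
unramified extension of $\Z_p$ that contains the values of $\chi_F$, and let
$\F'$ be its residue field. Through the action of $I$,
$$
 \mathcal E=\bigl(E(H)/E(H^-)\bigr)\otimes\cO'
$$
is a torsion-free module over the discrete valuation ring $\cO'[\zeta]$, where
$\zeta$ is a primitive $p^j$-th root of unity. As $\nu$ vanishes on $E(H^-)$,
we have a $D$-equivariant map
$$
 \tilde\nu:\mathcal E\to\F'[C_y],\qquad
 \tilde\nu(e)=\sum_{t\in C_y}\nu(te)\,t^{-1}.
$$

Write $D=D_p\times D'$, where $D_p$ is the Sylow $p$-subgroup. Let
$\mathcal E_0$ be the $\cO'[D_p]$-submodule of $\mathcal E$ generated by
$\sum_{t\in D'}\chi_F(t)\,tZ$. It is a quotient of
$$
 \Pi=\cO'[D_p]\otimes_{\cO'[I]}\cO'[\zeta],
$$
which is free of rank $|D_p/I|$ over $\cO'[\zeta]$.

The map $\tilde\nu$ sends $\mathcal E_0$ into a component of $\F'[C_y]$ that is
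isomorphic to the local ring $\F'[D_p/I]$. By \eqref{eqUnit}, the image of the
generator has non-zero augmentation. So $\mathcal E_0$ maps onto this ring,
and it needs at least $|D_p/I|$ generators over $\cO'[\zeta]$. Being
torsion-free, it must be isomorphic to $\Pi$.

Every character of $D_p$ that is faithful on $I$ occurs in
$\Pi\otimes\overline\Q_p$. In particular
$\sum_{t\in D}\chi\chi_F(t)\,tZ\neq0$. Thus the $(\chi\chi_F)^{-1}$-component
of $Z$ is non-zero, and so is its complex conjugate, the
$\chi\chi_F$-component. We conclude by Theorem \ref{thmGZ}(b).
\end{proof}

\begin{corollary}\label{corBSD}
Suppose that the base point and the trivial character form a unit pair. Let
$L/M$ be an abelian $p$-extension that corresponds to a quotient of
$T(F)\backslash T(\hat F)$ and is unramified outside $\fq\fn$. If $e$ is its
ramification index at $\fq$, then
$$
 \rk E(L)=\ord_{s=1}L(E/L,s)=\Bigl(1-\frac1e\Bigr)[L:M].
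$$
\end{corollary}

\begin{proof}
Sum Theorem \ref{thmMain} over the characters of $\Gal(L/M)$. Exactly
$[L:M]/e$ of them are unramified at $\fq$.
\end{proof}

\begin{theorem}\label{thmTower}
Let $E$, $p$ and $K$ satisfy {\rm(H1)} and {\rm(H2)}, and suppose that $p$ does
not divide the class number of $K$. Then there is a number field $k$ whose
$p$-class field tower contains fields $k'$ of arbitrarily large degree
$n=[k':k]$ with
$$
 \rk E(k')\ \ge\ \Bigl(1-\frac1p\Bigr)\frac{n}{\log_pn}.
$$
In particular, $E(k_\infty)$ has infinite rank.
\end{theorem}

\begin{proof}
By strong approximation, every class in $G(\Q)\backslash\cX_\Q$ contains an
element that agrees with the base point away from $\ell_0$. Choose such an
element $x$ with $\varphi_\Q(x)\not\equiv0$. The order of $C_x$ divides the
class number of $K$ times $(\ell_0+1)\ell_0^i$ for some $i$, so it is prime to
$p$. By Fourier inversion, $x$ belongs to a unit pair $(x,\chi_0)$. Let $H_0/K$
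be the extension cut out by $\chi_0$.

Take $S$ and $r$ from Lemma \ref{lemGS} below, and set
$$
 k=H_0\bigl(\sqrt[p]{m}\bigr),\qquad m=qr\prod_{\ell\in S}\ell .
$$
Let $F$ be one of the fields given by that lemma, and take $\fn=r\cO_F$.
Consider the largest quotient of $T(F)\backslash T(\hat F)$ of $p$-power order
that is unramified outside $\fq\fn$. There are $d+1$ primes dividing $\fq\fn$,
and each has norm $-1$ modulo $p$. By Remark \ref{rmUnits}, their inertia
groups are non-trivial cyclic groups which generate their direct product.
Dividing by their $p$-th powers, we obtain an extension $L/M$ with
ramification index $p$ at each of these primes, and with $[L:M]\ge p^{d+1}$.

The extension $L/K$ is ramified only above $m$, with indices dividing $p$. By
Abhyankar's lemma, $k'=kL$ is unramified over $k$. The Galois closure of $L/K$
is a $p$-extension, so $k'\subset k_\infty$.

The character $\chi_F$ factors through $\Gal(H_0M/M)$. Applying Theorem
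\ref{thmMain} to the characters of $\Gal(L/M)$ that are ramified at $\fq$, we
find
$$
 \rk E(k')\ge\Bigl(1-\frac1p\Bigr)[L:M]\ge\Bigl(1-\frac1p\Bigr)\frac nd .
$$
Finally $n\ge2dp^{d+1}/[k:\Q]$, so $d\le\log_pn$ once $d$ is large.
\end{proof}

\begin{remark}
For $k'/k$ unramified, the field $k'(E[2])$ has bounded root discriminant. The
logarithm of its class number is therefore $O(n)$, and a $2$-descent gives
$\rk E(k')=O(n)$.
\end{remark}

\begin{corollary}\label{corEx}
For every odd prime $p$, the conclusion of Theorem \ref{thmTower} holds for
infinitely many elliptic curves over $\Q$. For $p=3$ and $E=X_1(11)$, both
Theorem \ref{thmTower} and Corollary \ref{corBSD} apply, with $K=\Q(i)$.
\end{corollary}

\begin{proof}
Take $K=\Q(i)$ and a prime $q\equiv-1\bmod4p$. The curve $y^2+xy=x^3+t$ has
$c_4=1$ and $\Delta_E=-t(1+432t)$. There are infinitely many positive multiples
$t\equiv3\bmod4$ of $q$ for which $\Delta_E$ is squarefree and prime to $p$.
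For these $E$ is semistable and $N\equiv3\bmod4$, so (H2) holds.

The image of $\rb$ contains a transvection, so $\rb$ is either surjective or
reducible. In the second case $p$ would divide the number of points of $E$
modulo $2$ (\cite{Se} \S5.4). That number is $4$, so (H1) holds.

The curve $X_1(11)$ has $\Delta_E=-11$ and five points modulo $2$, so the same
argument applies with $p=3$ and $q=11$. There are two classes in
$G(\Q)\backslash\cX_\Q$. Their stabilisers have orders $2$ and $3$, and the
first contains the base point. Since $\varphi_\Q$ is orthogonal to the
constants, its values are $\pm(2,-3)$. The period at the base point is thus
$\pm2$.
\end{proof}

\subsection*{Valuations of Heegner points}

We now construct the point used in the proof of Theorem \ref{thmMain}. Over
$\Q$ the computation goes back to Bertolini, Darmon and Edixhoven \cite{BD}.

\begin{proposition}\label{propVal}
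Let $y$, $C'$ and $H'$ be as in the proof of Theorem \ref{thmMain}. There are a
morphism $\Psi:X\to E$ as in Theorem \ref{thmGZ}{\rm(b)}, a CM point
$P\in X(H')$ and an integer $b$ prime to $p$, such that
$$
 \val\Psi(tP)=\frac{b\,\varphi_F(ty)}{\kappa+1}\qquad(t\in C').
$$
\end{proposition}

\begin{proof}
Put $B_F=B\otimes F$. Let $B'$ be the quaternion algebra over $F$ obtained from
$B_F$ by changing the invariants at $\fq$ and at one real place. Embed $M$ in
$B'$, and identify the finite ad\`eles of $B'$ and of $B_F$ away from $\fq$,
compatibly with $M$. Let $X$ be the Shimura curve for $B'$ whose level contains
the centre, agrees with that of $\cX_F$ away from $\fq$, and is Iwahori at
$\fq$.

Let $P$ be the CM point given by $y$ away from $\fq$, and at $\fq$ by an edge
leaving the vertex fixed by $T(F_\fq)$. Its stabiliser is $V'$. By Shimura's
reciprocity law it is defined over $H'$, and $C'$ acts on it by translation.

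Let $X_1\to X$ be the Galois cover given by a sufficiently small normal compact
open subgroup away from $\fq$. Let $\pi:X_1\to X_0$ be the map to the curve of
maximal level at $\fq$ that takes an edge to its origin. We recall the
reduction of these curves at $\fq$ (see \cite{Ca1}, \cite{Ja}).

The curve $X_0$ has a smooth model, and $X_1$ has a regular semistable model.
The special fibre of $X_1$ consists of two copies of that of $X_0$, crossing
at the supersingular points. The map $\pi$ is an isomorphism on one copy, and
is purely inseparable of degree $\kappa$ on the other. The supersingular points
form a double coset space for $B_F^\times$, compatibly with the Hecke operators
away from $\fq$, so we may regard $\varphi_F$ as a function on them. For a
suitable choice of the identification above, any lift of $tP$ reduces to a
supersingular point lying over the class of $ty$ (\cite{CV1} \S3).

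\smallskip
\emph{The morphism.}
Let $\mathcal J$ be the Jacobian of $X_1$. The character group of its toric
part at $\fq$ is the first homology of the dual graph. It consists of the
integer-valued functions on the supersingular points that have sum zero on each
geometric component. By Lemma \ref{lemEis}, we can choose a good prime $\mu$
that acts trivially on the set of components and has
$a_\mu\not\equiv N\mu+1$. Put $\eta=T_\mu-N\mu-1$. Then $\eta$ kills the sums
over the components and multiplies $\varphi_F$ by a non-zero integer. So
$\varphi_F$ lies in the character group.

A homomorphism $h:\mathcal J\to E$ over $F$ induces a character $v(h)$ of the
toric part, and $v(h)$ determines $h$. Consider the largest quotient of
$\mathcal J$ on which the centre acts trivially and the good $T_\lambda$ act by
$a_\lambda$. By the Eichler--Shimura relation and Faltings' isogeny theorem, it
is isogenous to a power of $E$. So $v(h)=b_0\varphi_F$ for some $h$ and some
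integer $b_0>0$. Take $b_0$ minimal.

We claim that $p\nmid b_0$. Otherwise $h$ kills the toric part of
$\mathcal J[p]$. Inertia acts trivially on the quotient by the toric part, so
$h(\mathcal J[p])$ is a $G_F$-submodule of $E[p]$ that is unramified at $\fq$.
It is zero by (H1). Then $h$ is divisible by $p$, contradicting minimality.

Define $\Psi(z)=h(\eta z)$ on $X_1$. The group of the cover $X_1\to X$ fixes
$\varphi_F$, and hence $h$. So $\Psi$ descends to $X$. It kills the Hodge
classes because $\eta$ does.

\smallskip
\emph{The valuation.}
Let $z\in X_1$ be a lift of $tP$, or a point in the support of $T_\mu$ applied
to such a lift. The CM point $\pi(z)$ is fixed by the units of $M_\fq$, so it
is defined over an unramified extension of $F_\fq$. Over the completion of the
maximal unramified extension, choose a formal parameter $\xi$ on the residue
disc of $X_0$ that vanishes at $\pi(z)$.

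The completed local ring of $X_1$ at the reduction of $z$ has coordinates
$s_1,s_2$ with $s_1s_2=q$. Take $s_2$ to be the coordinate on the branch where
$\pi$ is inseparable. Then
$$
 \pi^*\xi\equiv u_1s_1+u_2s_2^{\kappa}\pmod q
$$
for some units $u_1,u_2$. At $z$ the left-hand side vanishes, and
$0<\ord s_1<1$. Hence $\ord s_1=\kappa\ord s_2$, that is
$\ord s_2=1/(\kappa+1)$. So $z$ retracts to the point of its edge in the dual
graph at distance $1/(\kappa+1)$ from the inseparable copy.

For a divisor of degree zero on each component, the valuation of its image
under $h$ is the integral of the cycle $v(h)$ along a chain bounding its
retraction to the graph (see \cite{BR}, or the appendix to \cite{BD}). Apply
this to the image under $\eta$ of a lift of $tP$. We obtain
$$
 \val\Psi(tP)=\pm\frac{b_0\,(a_\mu-N\mu-1)\,\varphi_F(ty)}{\kappa+1},
$$
with a sign that does not depend on $t$.
\end{proof}

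\subsection*{An infinite allowable tower}

To finish the proof of Theorem \ref{thmTower}, we need allowable fields of
unbounded degree with a fixed set of ramified primes. We obtain them by adding
relations to a Golod--Shafarevich group, as Hajir, Maire and Ramakrishna do in
\cite{HMR}.

\begin{lemma}\label{lemGS}
There are a finite set of primes $S$ and a prime $r\nmid N$, inert in $K$ and
with $r\equiv-1$ and $a_r\not\equiv0$, that have the following property. There
are allowable fields of arbitrarily large degree, ramified exactly at $S$, in
which $r$ splits completely.
\end{lemma}

\begin{proof}
For $\ell\equiv1\bmod p$, let $F_{(\ell)}$ be the subfield of degree $p$ of
$\Q(\mu_\ell)$. We choose primes $\ell_1,\dots,\ell_{13}$ successively. Let
$\Omega$ be generated by $\mu_{p^2}$, and by $\sqrt[p]{\ell_i}$ and
$F_{(\ell_i)}$ for $i<j$. This is a Galois $p$-extension of $\Q(\mu_p)$.

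Take $\sigma\in G_\Q$ that is non-trivial on $K$ and has $\rb(\sigma)$ of order
$4$ in $\SL_2(\F_p)$. Raising $\sigma$ to a power of $p$ preserves these
properties and makes it trivial on $\Omega$. Let $\ell_j\nmid N$ be a new prime
with this Frobenius in $\Omega K(E[p])$. Then $\ell_j$ is inert in $K$, and we
have $\ell_j\equiv1\bmod p^2$ and $a_{\ell_j}\equiv0$. Moreover, each of the
chosen primes is a $p$-th power modulo each of the others.

Put $S=\{\ell_1,\dots,\ell_{13}\}$, and let $F_0$ be the compositum of the
$F_{(\ell)}$ for $\ell\in S$. In $F_0$ the decomposition group at each
$\ell\in S$ equals the inertia group, and has order $p$. As $\rb$ is surjective
on $G_{KF_0}$, we can choose $r$ as in the statement and split completely in
$F_0$.

The Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside
$S$ has $13$ generators and $13$ relations, and its Frattini quotient is
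$\Gal(F_0/\Q)$ (\cite{Ko} Chapter 11). A decomposition group at $\ell\in S$ is
generated by a generator $\tau_\ell$ of inertia and a Frobenius element
$\sigma_\ell$. We may take $\sigma_\ell$ to be trivial on $F_0$.

Impose the relations $\tau_\ell^p=\sigma_\ell=1$ for $\ell\in S$, and kill a
Frobenius element at $r$. All of these elements lie in the Frattini subgroup.
So the quotient has $13$ generators and at most $40<13^2/4$ relations, and it
is infinite by the Golod--Shafarevich theorem. Its finite quotients that map
onto $\Gal(F_0/\Q)$ give the required fields.
\end{proof}

\end{document}
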